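\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}

\title{Pancyclic Graphs With As Few Edges As Possible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the minimum number of edges in a pancyclic graph with $n$ vertices is $n+\log_2 n+\log^* n+O(1)$, which settles a problem of Bondy and Erd\H{o}s from 1971. More generally, if only the cycle lengths from $\ell$ to $n$ are required, where $3\le\ell\le n/2$, then the minimum is $n+\log_2 n+\log^* n-\log^*\ell+O(1)$.
\end{abstract}

\section{Introduction}\label{intro}

A simple graph with $n$ vertices is {\em pancyclic\/} if it has a cycle of every length from $3$ to $n$. Let $n+h(n)$ be the smallest number of edges in such a graph. All logarithms are to base $2$, and $\log^* x$ is the number of times the logarithm must be applied to $x$ to reach a value at most $1$.

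In his 1971 paper on pancyclic graphs, Bondy~\cite{bon} stated without proof that
$$
\log(n-1)-1\le h(n)\le \log n+\log^* n+O(1).
$$
The lower bound comes from counting the elements of the cycle space. It was written out by Griffin~\cite{gri}, who also computed $h(n)$ for small $n$. A proof of the upper bound appears in the book of George, Khodkar, and Wallis~\cite{gkw}. Erd\H{o}s~\cite{erd} expected the upper bound to be nearer the truth, but could not show even that $h(n)-\log n\to\infty$. Whether $h(n)\ge\log n+\log^* n-O(1)$ is Problem 1016 in Bloom's collection~\cite{blo}. Alon and Krivelevich~\cite{ak} have since studied the corresponding question for subgraphs of random graphs.

The natural way to improve the lower bound is to show that many elements of the cycle space are not cycles. Entringer and Slater~\cite{es} asked how large the proportion of cycles can be. Aldred and Thomassen~\cite{at} bounded it by $15/16$ in large graphs, and by $1/2+o(1)$ in planar graphs. Their work is the closest to ours in method. However, the proportion exceeds $1/2$ in a prism, so a bound of this type can only change the additive constant. We know of no earlier lower bound for $h(n)$ that exceeds $\log n$ by an unbounded amount.

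Here we prove that Bondy's upper bound is the truth. Our lower bound holds whenever the cycle lengths include an arithmetic progression, whether or not the graph is Hamiltonian. The plan loosely resembles the work of Goh, Koh, Sagan, and Vatter~\cite{gksv} on maximal independent sets in graphs with few cycles. They use ears to track how cycles accumulate, and they count by splitting off a small piece of the graph, multiplying the number of its states by a bound for the rest. We use none of their theorems, but we do something similar with cycle lengths. The small piece is a subgraph containing the short cycles, and its state is the number of its edges that a cycle uses. The rest of the graph saves a factor of nearly $2$, and this saving can be collected again at each of about $\log^* n$ scales.

The next section describes the graphs that attain the bound and proves the lemmas that give the factor of $2$. Our main result, Theorem~\ref{main}, is stated and proved in Section~\ref{pmt}.

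\section{Extremal graphs and lemmas}

For $3\le\ell\le n/2$, let $n+h(n,\ell)$ be the smallest number of edges in a simple graph with $n$ vertices that has a cycle of every length from $\ell$ to $n$. Thus $h(n)=h(n,3)$. The following graph $B(n,\ell)$ is a truncated form of the known construction for Bondy's upper bound~\cite{gkw}. It is extremal up to a bounded number of edges.

Put $p_i=2^i+i-1$, and let $k$ be the largest integer with $p_k\le n-1$, so that $2\le k\le\log n$. Start with a cycle on the vertices $0,1,\ldots,n-1$, in that order, and add the {\em shortcuts\/} $p_ip_{i+1}$ for $0\le i<k$. Set $i_0=k$ and, as long as $i_s\ge\ell$, set $i_{s+1}=\lceil\log i_s\rceil$. This gives a decreasing sequence $i_0,\ldots,i_\sigma$ with $2\le i_\sigma<\ell$. Finally, join $0$ to each $p_{i_s}$ to which it is not yet adjacent.

\begin{proposition}\label{upper}
The graph $B(n,\ell)$ has cycles of all lengths from $\ell$ to $n$, and
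$$
h(n,\ell)\le \log n+\log^* n-\log^*\ell+1.
$$
\end{proposition}

\begin{proof}
The shortcut $p_ip_{i+1}$ saves $2^i$ edges. So for $j\le k$ there are paths from $0$ to $p_j$, within $\{0,\ldots,p_j\}$, of all lengths from $j$ to $p_j$. When $j=i_s$, closing them with the edge $0p_j$ gives all cycle lengths from $j+1$ to $2^j+j$. Since $2^{i_{s+1}}\ge i_s$, these ranges cover everything from $i_\sigma+1$ to $2^k+k$. When $j=k$ we may instead close the paths with the remaining $n-p_k\le 2^k+1$ edges of the original cycle, and this supplies all the larger lengths up to $n$.

At most $k+\sigma+1$ edges were added. We have $\log^*\lceil\log x\rceil=\log^* x-1$ for integers $x\ge2$. So if $\sigma\ge1$ then
$$
\log^*\ell\le\log^* i_{\sigma-1}=\log^* k-\sigma+1\le\log^* n-\sigma .
$$
Hence $\sigma\le\log^* n-\log^*\ell$, which is also true when $\sigma=0$.
\end{proof}

From now on graphs may have loops and parallel edges. We often identify a subgraph with its edge set, so $|Z|$ is the length of a path or cycle $Z$, and $G-Z$ is obtained by deleting only the edges of $Z$. The {\em weight\/} of a walk or subgraph $Z$ is
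$$
w(Z):=2^{-|Z|}.
$$
If $G=(V,E)$ has $c(G)$ components, then its {\em cyclomatic number\/} is $r(G):=|E|-|V|+c(G)$. An {\em even subgraph\/} is a set of edges in which every vertex has even degree. The even subgraphs form a binary vector space of dimension $r(G)$, the cycle space. We write $\bC$ for a uniformly random even subgraph; see Grimmett and Janson~\cite{gj} for background. In a cubic graph, $\bC$ is a union of vertex-disjoint cycles.

For vertex-disjoint cycles $Z$ and $Z'$, let $\kappa(Z,Z')$ be the number of components of $G-Z-Z'$ that contain both a vertex of $Z$ and a vertex of $Z'$.

\begin{proposition}\label{basic}
Let $Z$ be a cycle in a connected graph $G$.
\begin{enumerate}
\item[(1)] We have $\bP(Z\subseteq\bC)=2^{c(G-Z)-1}w(Z)\ge w(Z)$.
\item[(2)] If $Z'$ is a cycle vertex-disjoint from $Z$ then
$$
\bP(Z\cup Z'\subseteq\bC)=2^{\kappa(Z,Z')-1}\,\bP(Z\subseteq\bC)\,\bP(Z'\subseteq\bC).
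$$
\item[(3)] If $Z,Z_1,\ldots,Z_m$ are vertex-disjoint cycles and $\kappa(Z,Z_i)\ge3$ for all $i$, then $m\le|Z|$.
\end{enumerate}
\end{proposition}

\begin{proof}
For any even subgraph $D$, the map $C\mapsto C\setminus D$ is a bijection from the even subgraphs containing $D$ to the even subgraphs of $G-D$. Therefore
$$
\bP(D\subseteq\bC)=2^{r(G-D)-r(G)}=2^{c(G-D)-1}w(D),
$$
which gives (1). Suppose that $b$ components of $G-Z-Z'$ meet only $Z$ and that $b'$ meet only $Z'$. Then $c(G-Z-Z')=b+b'+\kappa(Z,Z')$, while $c(G-Z)=b+1$ and $c(G-Z')=b'+1$. This gives (2).

For (3), contract each $Z_i$ to a vertex $z_i$ in $G-Z$. Take a spanning tree in each component of the result, and repeatedly delete leaves that are not vertices of $Z$. Since $\kappa(Z,Z_i)\ge3$, there are three vertices of $Z$ in the component of $z_i$ such that every path between two of them passes through $z_i$. So $z_i$ has degree at least $3$ in our forest. A forest with at most $|Z|$ leaves has at most $|Z|$ such vertices.
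\end{proof}

Part (2) shows that two cycles are correlated by a factor of at most $2$ unless $\kappa\ge3$. This is the source of the constant $1/2$ in the next three lemmas.

\begin{lemma}\label{moment}
Let $\cZ$ be a family of cycles in a connected cubic graph, let $X$ be the number of them contained in $\bC$, and let $\mu=\bE X\ge1$. Suppose that
$$
\sum\bP(Z\cup Z'\subseteq\bC)\le\beta\mu,
$$
where the sum is over ordered pairs of vertex-disjoint $Z,Z'\in\cZ$ with $\kappa(Z,Z')\ge3$. Then
$$
\bP(X\ge2)\ge\frac12-\frac{\beta+5}{4\mu}.
$$
\end{lemma}

\begin{proof}
Distinct cycles contained in $\bC$ are vertex-disjoint, so Proposition~\ref{basic}~(2) gives $\bE X^2\le 2\mu^2+(\beta+1)\mu$. The event $X\ge2$ contributes at least $\mu-1$ to $\bE X$. By the Cauchy--Schwarz inequality,
$$
\bP(X\ge2)\ge\frac{(\mu-1)^2}{\bE X^2}\ge\frac{\mu-2}{2\mu+\beta+1}\ge\frac12-\frac{\beta+5}{4\mu}.\qedhere
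$$
\end{proof}

The next lemma carries most of the work. Its proof uses three familiar devices: passing to a minimal set with sublinear boundary, in the spirit of Koml\'os and Szemer\'edi~\cite{ks}; counting non-backtracking walks, as in Alon, Hoory, and Linial~\cite{ahl}; and splitting two walks at their first meeting, as in the study of intersections of Markov chains~\cite{lps}. For a vertex set $A$, let $\partial A$ be the set of edges with exactly one end in $A$.

\begin{lemma}\label{cubic}
Let $L=2^\lambda$, where $\lambda$ is a sufficiently large integer. Let $G=(V,E)$ be a connected cubic graph with $L^{100}\le|V|\le L^{200}$, and let $S\subseteq V$ with $|S|\le L^{40}$. Then with probability at least $1/2-3000/\lambda$, there are two cycles in $\bC$ that avoid $S$.
\end{lemma}

\begin{proof}
Let $W$ be the total weight of the cycles of length at most $L$ that avoid $S$. Suppose first that $W\ge L^2$, and apply Lemma~\ref{moment} to these cycles. We have $\mu\ge L^2$ by Proposition~\ref{basic}~(1). Applying part (3) to the cycles of $\bC$ shows that we may take $\beta=L$. The resulting bound is stronger than required, so from now on we assume that
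\begin{equation}\label{few}
W<L^2.
\end{equation}

Put $\gamma=20\lambda$. By \eqref{few}, at most $L^{42}$ cycles of length at most $2\gamma$ avoid $S$. Remove their vertices and those of $S$ from $V$. At most $2L^{43}$ vertices are removed, so the remaining set $A_0$ satisfies $|\partial A_0|\le 6L^{43}\le\sqrt{|A_0|}$. Let $A$ be a minimal nonempty subset of $A_0$ with $|\partial A|\le\sqrt{|A|}$. Write $N=|A|$, and let $H$ be the subgraph induced by $A$. Then $H$ has no cycle of length at most $2\gamma$. Call a vertex of $H$ {\em deficient\/} if its degree in $H$ is less than $3$. There are at most $\sqrt N$ of these.

\begin{claim}\label{expand}
If $B\subseteq A$, at most $2L$ edges join $B$ to $A\setminus B$, and $|B|\ge64L^2$, then $|B|>N/2$.
\end{claim}

Suppose that $b=|B|\le N/2$. By the minimality of $A$,
$$
4L\ge|\partial B|+|\partial(A\setminus B)|-|\partial A|>\sqrt b+\sqrt{N-b}-\sqrt N\ge\sqrt b/2,
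$$
where the last step uses $\sqrt N-\sqrt{N-b}\le b/(\sqrt{2b}+\sqrt b)$. So $b<64L^2$, and the claim follows.

We record three estimates for walks in $H$. All our walks are directed and non-backtracking.
\begin{enumerate}
\item[(a)] The walks of a given length that start at a given vertex have total weight at most $3/2$. The same is true of those that end there.
\item[(b)] The paths between two given vertices whose lengths lie between $\gamma$ and $2L$ have total weight at most $L^{-18}$.
\item[(c)] If $U\subseteq A$ contains all deficient vertices, then the walks of length $t\ge1$ that avoid $U$ have total weight at least $\frac32(N-(t+1)|U|)$.
\end{enumerate}
Estimate (a) is clear. For (b), a walk of length at most $\gamma$ is determined by its ends. So a path of length $t\ge\gamma$ with given ends is determined by its first $t-\gamma$ edges. These paths thus have weight at most $\frac32L^{-20}$ for each $t$, and we sum over $t$. For (c), start with the $N-|U|$ vertices outside $U$. The first step multiplies the total weight by $3/2$ and each later step preserves it, except that we discard the walks entering $U$. By (a), this costs at most $\frac32|U|$ per step.

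Since $H$ has at least $N$ edges, it has a cycle, and so $N>2\gamma$ is large. Apply (c) to the set of deficient vertices with $t=\min(\gamma,\lfloor\sqrt N/2\rfloor-1)$. We obtain at least $\frac34N2^t$ walks, each determined by its ends, and hence $N\ge\frac342^t$. As $N$ is large, this forces $t=\gamma$. Thus
$$
\tfrac34L^{20}\le N\le L^{200}.
$$

Now put $d=3\lambda$, and let $U$ be the set of vertices within distance $d$ in $H$ of a deficient vertex. Then $|U|\le3L^3\sqrt N$, so $(L+1)|U|\le N/L$. Let $H'$ be the subgraph induced by $A\setminus U$.

\begin{claim}\label{birthday}
The cycles of $H'$ of length at most $L$ have total weight at least $\lambda/1600$.
\end{claim}

Let $1\le t\le L$. A walk of length $t$ in $H'$ that is not a path has a segment that traverses a cycle. Given the cycle, there are at most $L$ positions for the segment, at most $2L$ ways to traverse it, and at most two choices for each other step. So these walks have total weight at most $2L^2W<2L^4$. By (c), the directed paths of length $t$ in $H'$ therefore have total weight at least $N$.

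Let $M$ be a power of $2$ with $400\lambda\le M\le L/2$, and define
$$
\alpha(M):=\sum_{Z}|Z|\,w(Z),
$$
where the sum is over the cycles of $H'$ of length at most $2M$. The directed paths in $H'$ with lengths in $(M/2,M]$ have total weight at least $NM/2$. There are at most $N^2$ choices for their ends, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{pairs}
\sum_{(P,Q)}w(P)w(Q)\ge M^2/4,
\end{equation}
where the sum is over ordered pairs of these paths with the same first vertex and the same last vertex. By (a), the pairs with $P=Q$ contribute at most $\frac32N2^{-M/2}\le\frac32$.

To bound the other pairs we need two sums. First, (a) shows that $\sum w(T)^2\le5/2$, where $T$ runs over all paths starting at a given vertex, including the trivial one. The same holds for paths ending there. Second, fix $x$, and let $f(y)$ be the total weight of the paths of length at most $M$ from $x$ to $y$ in $H$. Write $f=f_1+f_2$, where $f_1$ counts the paths of length less than $\gamma$. For each $y$ there is at most one such path, and $f_2(y)\le L^{-18}$ by (b). Hence
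$$
\sum_yf(y)^2\le\sum_yf_1(y)^2+2L^{-18}\sum_yf(y)\le\frac52+2L^{-18}\Bigl(1+\frac{3M}2\Bigr)\le3.
$$

Now take a pair in \eqref{pairs} with $P\ne Q$. Let $T$ be their longest common initial segment, ending at $u$, and let $x$ be the first vertex of $Q$ after $u$ that lies on $P$. The parts of $P$ and $Q$ from $u$ to $x$ form a cycle $Z$ of $H'$ with $|Z|\le2M$. The parts after $x$ are paths $P'$ and $Q'$ with a common last vertex, and
$$
w(P)w(Q)=w(T)^2\,w(Z)\,w(P')w(Q').
$$
Given $Z$, there are at most $2|Z|^2$ choices for $u$, $x$, and the arc belonging to $P$. Together with $T$, $P'$, and $Q'$, these determine the pair. So the pairs with $P\ne Q$ contribute at most
$$
\frac52\cdot3\cdot\sum_Z2|Z|^2w(Z)\le30M\alpha(M).
$$
Comparison with \eqref{pairs} gives $\alpha(M)/M\ge1/200$.

Sum this over the permitted values of $M$, of which there are at least $\lambda/2$. A cycle $Z$ contributes only when $M\ge|Z|/2$, and so it contributes at most $4w(Z)$ in all. This proves Claim~\ref{birthday}.

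An {\em ear\/} of a cycle $Z$ is a nontrivial path in $H$ whose two ends lie on $Z$ and which has no other vertex, and no edge, in $Z$. Let $\eta(Z)$ be the total weight of the ears of $Z$ of length at most $2L$. Call $Z$ {\em clean\/} if it lies in $H'$, has length at most $L$, and satisfies $\eta(Z)\le L^{-7}$. A clean cycle has no ear of length at most $2d$, since such an ear has weight at least $L^{-6}$.

\begin{claim}\label{clean}
The clean cycles have total weight at least $\lambda/2000$.
\end{claim}

A cycle $Z$ of $H'$ of length at most $L$, together with an ear of length at most $2L$, forms a subgraph made of three paths between two vertices. Each such subgraph arises in at most three ways. Deleting a longest of the three paths leaves a cycle $Y$ of $H$ with $|Y|\le L$, and the deleted path has length at least $|Y|/2>\gamma$. Choosing $Y$, then the two ends, and then the path, we get from \eqref{few} and (b) that
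$$
\sum_Zw(Z)\eta(Z)\le3\cdot W\cdot L^2\cdot L^{-18}\le3L^{-14}.
$$
So those cycles in Claim~\ref{birthday} that are not clean have total weight at most $3L^{-7}$, and Claim~\ref{clean} follows.

\begin{claim}\label{giant}
If $Z$ is clean then $G-Z$ is connected. If $Z$ and $Z'$ are clean, vertex-disjoint, and joined by exactly $m$ edges, then $\kappa(Z,Z')\le m+1$.
\end{claim}

We treat both statements together, taking $Z'$ to be empty for the first. Let $z$ be a vertex of $Z$ and let $zy$ be its third edge. This edge lies in $H$, and $y$ is not on $Z$ because $Z$ has no ear of length $1$. If $y$ is on $Z'$, then the edge $zy$ is a whole component of $G-Z-Z'$.

Suppose that $y$ is not on $Z'$. Since $z\notin U$ and $H$ has no cycle of length at most $2d$, the paths of length at most $d$ that begin with $zy$ form a tree in $H$. Below $y$ it consists of two complete binary trees, each with $2^{d-2}=L^3/4$ leaves. Neither of them meets $Z$, and they do not both meet $Z'$, since otherwise $Z$ or $Z'$ would have an ear of length at most $2d$. So one of them lies entirely in the component of $z$ in $G-Z-Z'$.

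Let $B$ be the intersection of this component with $A$. Every edge from $B$ to $A\setminus B$ belongs to $Z\cup Z'$, and $|B|\ge L^3/4\ge64L^2$. By Claim~\ref{expand} we have $|B|>N/2$. Only one component can contain more than half of $A$, so all such vertices $z$ lie in the same component. This proves the second statement. It also proves the first, because every component of $G-Z$ meets $Z$.

To finish, we apply Lemma~\ref{moment} to the clean cycles, all of which avoid $S$. By Claim~\ref{giant} and Proposition~\ref{basic}~(1), each of them has $\bP(Z\subseteq\bC)=w(Z)$. So $\mu\ge\lambda/2000$ by Claim~\ref{clean}.

Fix a clean $Z$, and let $Z'$ be a clean cycle disjoint from it with $\kappa(Z,Z')\ge3$. By Claim~\ref{giant}, they are joined by $m\ge2$ edges and
$$
\bP(Z\cup Z'\subseteq\bC)\le w(Z)\cdot2^mw(Z').
$$
The joining edges have distinct ends because $G$ is cubic. They divide $Z'$ into $m$ paths, which extend to ears $Q_1,\ldots,Q_m$ of $Z$, each of length at most $2L$. These ears determine $Z'$, and their total length is $|Z'|+2m$. Thus $2^mw(Z')=\prod_i8w(Q_i)$, and summing over $Z'$ gives
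$$
\sum_{Z'}\bP(Z\cup Z'\subseteq\bC)\le w(Z)\sum_{m\ge2}\bigl(8\eta(Z)\bigr)^m\le w(Z).
$$
We may therefore take $\beta=1$, and the probability in question is at least $1/2-3/(2\mu)\ge1/2-3000/\lambda$.
\end{proof}

We pass to arbitrary graphs by the usual reduction to the cubic case, as in~\cite{es}.

\begin{lemma}\label{half}
There is an absolute constant $K>0$ with the following property. Let $G$ be a graph with cyclomatic number $r\ge2$, and let $F$ be a set of at most $r^{1/4}$ edges. Then with probability at least $1/2-K/\log r$, the set $\bC\setminus F$ contains two edge-disjoint cycles.
\end{lemma}

\begin{proof}
By increasing $K$ we may assume that $r$ is large. Make $G$ connected by adding bridges, repeatedly delete vertices of degree $1$, and suppress vertices of degree $2$. While some vertex $v$ has degree at least $4$, move two of its edge ends to a new vertex and join that vertex to $v$. Each step induces a bijection on even subgraphs. The result is a connected cubic graph $G'$ with $2r-2$ vertices.

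Let $S$ consist of the ends of those edges of $G'$ that arise from a path or cycle of $G$ containing an edge of $F$. Then $|S|\le2|F|$. Two disjoint cycles of $G'$ that avoid $S$ correspond to two edge-disjoint nonempty even subgraphs of $G$ that avoid $F$, and each of these contains a cycle.

Let $L$ be the largest power of $2$ with $L^{100}\le2r-2$. Then $r\le 2r-2<(2L)^{100}\le L^{200}$ and $|S|\le2(2L)^{25}\le L^{40}$. So Lemma~\ref{cubic} applies, with $\lambda\ge(\log r)/200$.
\end{proof}

The event in Lemma~\ref{half} depends only on the edges outside $F$. So when it occurs, no change within $F$ can turn $\bC$ into a cycle. This is what will let us use the lemma repeatedly.

\section{Proof of the main theorem}\label{pmt}

With Lemma~\ref{half} in hand we can match the construction of Proposition~\ref{upper}.

\begin{theorem}\label{main}
There is an absolute constant $c$ for which the following hold.
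\begin{enumerate}
\item[(I)] Let $a$, $q$, and $t$ be positive integers. If $G$ has a cycle of each of the lengths $a,a+q,\ldots,a+(t-1)q$, then
$$
r(G)\ge\log t+\log^*t-\log^*(a+q)-c.
$$
\item[(II)] If $3\le\ell\le n/2$ then
$$
-c\le h(n,\ell)-(\log n+\log^*n-\log^*\ell)\le1.
$$
In particular, $h(n)=\log n+\log^*n+O(1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $0\le i<t$, fix a cycle $Z_i$ of length $a+iq$. We build spanning subgraphs $H_0\subset H_1\subset\cdots\subset H_R$ of $G$ with $r(H_j)=j$, starting from the subgraph with no edges. Given $H_j$, let $x_j$ be the largest $x\le t$ such that $H_j$ contains $Z_0,\ldots,Z_{x-1}$. If $x_j=t$, stop and put $R=j$. Otherwise add the missing edges of $Z_{x_j}$ one at a time until the cyclomatic number rises, and call the result $H_{j+1}$. It must rise, because $Z_{x_j}$ is not a cycle of $H_j$, and a single edge raises it by at most one.

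Since $H_j$ has only $2^j$ even subgraphs, we have $x_j\le2^j$. In particular $\log t\le R\le r(G)$. The construction also gives
\begin{equation}\label{size}
|H_j|\le ja+q\sum_{i<j}x_i.
\end{equation}
Define
$$
y(k):=\max\{x_j/2^j : k\le j\le R\},
$$
with $y(k)=0$ if $k>R$. Thus $y(k)\le1$ for all $k$. The next claim says that one exponentiation of the scale nearly halves this quantity.

\begin{claim}\label{step}
If $k\ge10(a+q)$ is an integer then
$$
y(2^{16k})\le\Bigl(\frac12+\frac Kk\Bigr)\bigl(y(k)+2^{1-k}\bigr).
$$
\end{claim}

Let $2^{16k}\le J\le R$, and let $F$ be the edge set of $H_{2k}$. Our assumption on $k$ implies that $2ka+1\le2^k$ and $q\le2^k$. So \eqref{size} gives
\begin{equation}\label{states}
\frac{|F|}q+1\le2^k+\sum_{i<k}2^i+y(k)\sum_{k\le i<2k}2^i\le2^{2k}\bigl(y(k)+2^{1-k}\bigr).
\end{equation}
In particular $|F|\le q2^{2k+1}\le2^{4k}\le J^{1/4}$.

Put two even subgraphs of $H_J$ in the same class if they agree outside $F$. The classes are the cosets of the cycle space of $H_{2k}$, so there are $2^{J-2k}$ of them, all of the same size. If the common part outside $F$ contains two edge-disjoint cycles, then no member of the class is a cycle. By Lemma~\ref{half}, the number of classes that contain a cycle is therefore at most
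$$
\Bigl(\frac12+\frac Kk\Bigr)2^{J-2k}.
$$
The sizes of the members of one class differ by at most $|F|$, so they include at most $|F|/q+1$ terms of our progression. But $H_J$ has cycles whose lengths are $x_J$ different terms of the progression. Using \eqref{states}, we conclude that
$$
x_J\le\Bigl(\frac12+\frac Kk\Bigr)2^{J-2k}\cdot2^{2k}\bigl(y(k)+2^{1-k}\bigr).
$$
Dividing by $2^J$ proves the claim.

Now let $k_0=10(a+q)$ and $k_{s+1}=2^{16k_s}$, and put $u_s=2^sy(k_s)$. Then $u_0\le1$, and Claim~\ref{step} becomes
$$
u_{s+1}\le\Bigl(1+\frac{2K}{k_s}\Bigr)\bigl(u_s+2^{s+1-k_s}\bigr).
$$
Since $k_s\ge20\cdot2^s$, we have $\sum_s2^{s+1-k_s}\le1$ and $\prod_s(1+2K/k_s)\le\exp(K)$. It follows that
\begin{equation}\label{decay}
y(k_s)\le2\exp(K)\,2^{-s}\qquad\text{for all $s\ge0$.}
\end{equation}

It remains to count the scales. The numbers $b_s=32k_s$ satisfy $b_{s+1}=32\cdot2^{b_s/2}\le2^{b_s}$. Also $\log^*(320x)\le\log^*x+3$ for $x\ge2$. Hence
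$$
\log^*k_s\le s+\log^*b_0\le s+\log^*(a+q)+3.
$$
Take $s=\log^*t-\log^*(a+q)-5$. If $s<0$, then (I) follows from $r(G)\ge\log t$. Otherwise $\log^*k_s\le\log^*t-2<\log^*(\log t)$, and so $k_s<\log t\le R$. Now \eqref{decay} gives
$$
t/2^R=x_R/2^R\le y(k_s)\le2\exp(K)\,2^{-s}.
$$
Thus $r(G)\ge R\ge\log t+s-\log(2\exp(K))$, which proves (I).

The upper bound in (II) is Proposition~\ref{upper}. For the lower bound, let $G$ have $n$ vertices and cycles of all lengths from $\ell$ to $n$. Then $G$ is connected, so it has $n+r(G)-1$ edges. Apply (I) with $a=\ell$, $q=1$, and $t=n-\ell+1>n/2$. We have $\log t\ge\log n-1$, $\log^*t\ge\log^*n-1$, and $\log^*(\ell+1)\le\log^*\ell+1$. So (II) follows after increasing $c$ by $4$.
\end{proof}

Taking $a=4$ and $q=2$ in part (I) shows that a bipancyclic graph, that is, a bipartite graph of even order $n$ with cycles of all even lengths from $4$ to $n$, also needs $n+\log n+\log^*n-O(1)$ edges. Theorem~\ref{main} closes the gap described in Section~\ref{intro} up to an additive constant. The constant produced by our proof is very large, and finding the exact value of $h(n)$ remains open.

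\end{document}
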